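\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Sharp small ball estimates for symmetric convex sets]{Sharp small ball estimates for Gaussian measures of symmetric convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Lata{\l}a and Oleszkiewicz on Gaussian small ball probabilities in terms of width, including its endpoint: a symmetric convex set $K$ with inradius $r$ and $\gamma(K)\le 1/2$ satisfies $\gamma(tK)\le (Ct)^{r^2}\gamma(K)$ for $t\in[0,1]$. In fact we find the optimal exponential rate for every $t$. The proof uses weighted Poincar\'e inequalities for odd functions to strengthen the (B) inequality for a family of rotationally invariant measures. By a related argument we show that the square of any norm of a Gaussian vector dominates, in the Laplace transform order, the gamma variable with the same mean and variance.
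\end{abstract}

\maketitle

\section{Introduction and main results}

How fast does the Gaussian measure of a convex set decay when the set is shrunk? This is the small ball problem, a basic question in the theory of Gaussian processes and in the local theory of normed spaces. Let $\gamma$ be the standard Gaussian measure on $\RR^n$, and let $K=-K$ be a closed convex set with nonempty interior and $\gamma(K)\le 1/2$. The S-inequality (\cite{LO99}) identifies strips as the sets with the slowest decay, so that $\gamma(tK)\le Ct\,\gamma(K)$ for $t\in[0,1]$. Vershynin suggested that the decay must be much faster when the inradius
\[
r(K)=\sup\{r>0:\ rB_2^n\subseteq K\}
\]
is large. This was confirmed by Lata{\l}a and Oleszkiewicz (\cite{LO05}), who proved that
\begin{equation}\label{eq:LO}
\gamma(tK)\le (2t)^{r(K)^2/4}\,\gamma(K),\qquad t\in[0,1].
\end{equation}
Klartag and Vershynin (\cite{KV}) then applied estimates of this type to negative moments of norms and to Dvoretzky's theorem.

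For the Euclidean ball of measure $1/2$ the true exponent is $n$, which is asymptotic to $r(K)^2$. Lata{\l}a and Oleszkiewicz conjectured that this is essentially the worst case (\cite[Conjecture 1]{LO05}): for every $\kappa\in(0,1)$ there should exist constants $C(\kappa)$ and $r_0(\kappa)$ such that
\begin{equation}\label{eq:conj}
\gamma(tK)\le \big(C(\kappa)\,t\big)^{\kappa\, r(K)^2}\gamma(K),\qquad t\in[0,1],
\end{equation}
whenever $\gamma(K)\le1/2$ and $r(K)\ge r_0(\kappa)$. They also ruled out the most natural approach, by showing that round cylinders do \emph{not} always have the slowest decay among sets of given measure and inradius. We are not aware of any improvement on the value $\kappa=1/4$ in the literature.

Later work went in another direction, and replaced $r(K)^2$ by larger parameters. Let $G$ be a random vector with law $\gamma$, let $N$ be a norm, and let $M$ be the median of $N(G)$. Paouris and Valettas (\cite{PV}) showed that
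\begin{equation}\label{eq:PV}
\PP\big(N(G)\le tM\big)\le \tfrac12\, t^{\,cM^2/\var N(G)},\qquad t\in(0,\tfrac12),
\end{equation}
for a small universal constant $c>0$; see \cite{PTV} and \cite{Mou} for subsequent developments. The proofs of \eqref{eq:LO} and \eqref{eq:PV} have the same two steps. One first estimates the measure at the scale $t=1/2$, by isoperimetry or by Ehrhard's inequality. One then passes to smaller scales by the (B) inequality of Cordero-Erausquin, Fradelizi and Maurey (\cite{CFM}), according to which
\begin{equation}\label{eq:B}
s\mapsto\gamma(e^sK)\quad\text{is log-concave on }\RR
\end{equation}
for every symmetric convex set $K$. Sharp forms of the first step are available for general convex functions (\cite{Val}, \cite{HTW}), but they make no use of symmetry or homogeneity, and they do not recover the behavior of the Euclidean norm.

The purpose of this paper is to prove the conjecture, and to give both \eqref{eq:LO} and \eqref{eq:PV} a sharp form. We write $|\cdot|$ and $\langle\cdot,\cdot\rangle$ for the Euclidean norm and scalar product. Seminorms are always assumed not to vanish identically. The answer is expressed through the function
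\[
\psi(t)=t\,e^{(1-t^2)/2},\qquad t\in[0,1],
\]
which increases from $0$ to $1$ and satisfies $\psi(t)\le\sqrt e\,t$.

\begin{thm}\label{thm:width}
Let $K\subset\RR^n$ be a closed symmetric convex set with inradius $r>0$ and $\gamma(K)\le1/2$. Then for every $t\in[0,1]$ we have
\[
\gamma(tK)\le 2\,\psi(t)^{r^2}\,\gamma(K)\qquad\text{and}\qquad \gamma(tK)\le\big(2\sqrt e\,t\big)^{r^2}\gamma(K).
\]
\end{thm}

Thus \eqref{eq:conj} holds even for $\kappa=1$, and with no restriction on the inradius. Euclidean balls show that $\kappa$ cannot exceed $1$, and that the function $\psi$ cannot be lowered at any point of $(0,1)$.

Our second result concerns the variance. It is invariant under multiplication of $N$ by a constant, and no Lipschitz condition appears in it.

\begin{thm}\label{thm:variance}
Let $N$ be a seminorm on $\RR^n$. For $p\ge1$ put
\[
k_p=\frac{p^2\,\big(\EE N(G)^p\big)^2}{2\var\big(N(G)^p\big)}.
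\]
Then for every $t\in[0,1]$,
\begin{equation}\label{eq:var-tail}
\PP\Big(N(G)\le t\,\big(\EE N(G)^p\big)^{1/p}\Big)\le\psi(t)^{k_p}.
\end{equation}
Moreover, for every $\lambda\ge0$,
\begin{equation}\label{eq:gamma}
\EE\exp\Big(-\lambda\,\frac{N(G)^2}{\EE N(G)^2}\Big)\le\Big(1+\frac{2\lambda}{k_2}\Big)^{-k_2/2}.
\end{equation}
\end{thm}

The right-hand side of \eqref{eq:gamma} is the Laplace transform of the gamma distribution that has the same mean and variance as $N(G)^2/\EE N(G)^2$. So equality holds when $N(x)=|Px|$ for an orthogonal projection $P$, in which case $k_2$ is the rank of $P$. When $N^2$ is a quadratic form, \eqref{eq:gamma} follows from an explicit computation and Jensen's inequality; the point is that it remains true for every norm.

To compare with \eqref{eq:PV} we recall a theorem of Kwapie\'n (\cite{Kw}): the median of an integrable convex function of $G$ does not exceed its mean. The case $p=1$ of \eqref{eq:var-tail} therefore gives
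\[
\PP\big(N(G)\le tM\big)\le\big(\sqrt e\,t\big)^{M^2/(2\var N(G))},\qquad t\in[0,1],
\]
and neither the factor $1/2$ in the exponent nor, for this exponent, the constant $\sqrt e$ can be improved. Since seminorms are allowed, these estimates apply to any centered Gaussian vector in a finite dimensional normed space.

We now describe what lies behind Theorem \ref{thm:width}. Rather than restricting the measure to $tK$, we multiply it by $e^{-\theta N^2/2}$, where $N$ is the gauge of $K$ normalized so that $N\le|\cdot|$. The functional form of the (B) inequality says that the total mass is a log-concave function of $\log\theta$. This cannot be used at $\theta=0$, where our information is. We will see that the mass is in fact a log-concave function of $\log(1+\theta)$, and the tangent line at $\theta=0$ then gives the sharp bound. The proof rests on the method by which Cordero-Erausquin and Rotem (\cite{CR}) established the (B) property of rotationally invariant measures, and it works for a whole family of such measures.

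\begin{thm}\label{thm:shifted}
Let $p\ge2$. Let $w:[0,\infty)\to\RR$ be non-decreasing, with $t\mapsto w(e^t)$ convex and $x\mapsto w(|x|)$ of class $C^2$ on $\RR^n$. Let $\mu$ be the probability measure with density proportional to $e^{-|x|^p/p-w(|x|)}$. Then for every seminorm $N\le|\cdot|$ the function
\[
s\mapsto\int e^{-(e^s-1)N^p/p}\dd\mu
\]
is log-concave on $[0,\infty)$. Consequently, if $k=\int N^p\dd\mu$, then for all $\theta\ge0$ and $t\in[0,1]$,
\begin{equation}\label{eq:mu-bounds}
\int e^{-\theta N^p/p}\dd\mu\le(1+\theta)^{-k/p}\qquad\text{and}\qquad
\mu\big(N\le t\,k^{1/p}\big)\le\big(t\,e^{(1-t^p)/p}\big)^{k}.
\end{equation}
\end{thm}

For $w=0$ and $N=|\cdot|$ the first inequality in \eqref{eq:mu-bounds} is an equality, for every $p$. For the Gaussian measure it reads
\begin{equation}\label{eq:chi}
\EE\, e^{-\theta N(G)^2/2}\le(1+\theta)^{-\EE N(G)^2/2}\qquad\text{whenever }N\le|\cdot|,
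\end{equation}
and we will check that equality holds for some $\theta>0$ only if $N(x)=|Px|$ for an orthogonal projection $P$. So round cylinders are the extremal sets after all, provided that one compares Laplace transforms instead of distribution functions.

The idea we take from \cite{CR}, which goes back to \cite{CFM} in the Gaussian case, is the following. In the $L^2$ method one solves an elliptic equation and is left with the Hessian of the solution. When the data are even the partial derivatives of the solution are odd, and a weighted Poincar\'e inequality for odd functions turns the Hessian into a second curvature term. Our proof of Theorem \ref{thm:variance} exploits parity in the same way, but for the potential of an optimal transport map. It is independent of the proof of Theorem \ref{thm:shifted}.

Section \ref{sec:spectral} contains the spectral inequality which is the local form of Theorem \ref{thm:shifted}. In Section \ref{sec:width} we deduce Theorems \ref{thm:shifted} and \ref{thm:width} and discuss their sharpness. Section \ref{sec:transport} is devoted to a transport inequality for even measures, from which Theorem \ref{thm:variance} is derived in Section \ref{sec:variance}. We finish in Section \ref{sec:sphere} with sharp estimates on the sphere, and with a comparison of moments that is valid for all rotationally invariant distributions.

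\section{A variance inequality for homogeneous perturbations}\label{sec:spectral}

Throughout this section $p$, $w$ and $\mu$ are as in Theorem \ref{thm:shifted}. Our goal is the following estimate.

\begin{prop}\label{prop:spectral}
Let $N\le|\cdot|$ be a seminorm, let $f=N^p/p$, and let $\theta\ge0$. If $\nu$ is the probability measure proportional to $e^{-\theta f}\mu$, then
\[
\var_\nu f\le\frac1{1+\theta}\int f\dd\nu .
\]
\end{prop}

The main tool is the weighted Poincar\'e inequality of Cordero-Erausquin and Rotem.

\begin{thm}[{\cite[Theorem 4]{CR}}]\label{thm:CR}
Let $\omega:(0,\infty)\to\RR$ be $C^1$ and non-decreasing. Let $v$ be an even convex function on $\RR^n$ such that the measure $\mathrm{d}\nu=e^{-\omega(|x|)-v(x)}\dd x$ is finite. Then every odd $C^1$ function $h$ satisfies
\[
\int\frac{\omega'(|x|)}{|x|}\,h^2\dd\nu\le\int|\nabla h|^2\dd\nu .
\]
\end{thm}

We first reduce to smooth norms. Every seminorm is a limit, uniformly on the unit sphere, of norms that are $C^\infty$ away from the origin (see \cite[Section 3.4]{Sch}). Multiplying these norms by constants tending to $1$ we can keep the condition $N\le|\cdot|$, and both sides of Proposition \ref{prop:spectral} pass to the limit by dominated convergence. So for the rest of the section $N$ is such a norm. In particular $\nabla f$ is locally Lipschitz on $\RR^n$, because $p\ge2$.

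Put
\[
\omega(\rho)=\frac{\rho^p}p+w(\rho),\qquad U(x)=\omega(|x|),\qquad a(x)=\frac{\omega'(|x|)}{|x|},
\]
so that $\nabla U(x)=a(x)x$. The density of $\nu$ is proportional to $e^{-V}$ with $V=U+\theta f$, and we let $Lu=\Delta u-\langle\nabla V,\nabla u\rangle$. We also set
\[
m=\int f\dd\nu,\qquad \ell(u)=\int\langle\nabla f,\nabla u\rangle\dd\nu,
\]
and we write $\|\cdot\|_2$ for the Hilbert--Schmidt norm of a matrix. Finally we fix cutoff functions $\chi_j(x)=\chi(x/j)$, where $\chi$ is smooth, compactly supported, radially non-increasing and equal to $1$ near the origin.

Theorem \ref{thm:CR} is an equality for linear functions when $v=0$, but not otherwise. The first lemma recovers what is lost. The device of subtracting a multiple of $|x|^2$ before using a Poincar\'e inequality is due to Eskenazis and Moschidis (\cite{EM}), and closely related estimates appear in \cite[Section 5]{CR} and in \cite{CE}.

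\begin{lem}\label{lem:hessian}
Every even $u\in C_c^\infty(\RR^n)$ satisfies
\[
\int\|\nabla^2u\|_2^2\dd\nu\ge\int a\,|\nabla u|^2\dd\nu+\theta\,\frac{\ell(u)^2}{pm}.
\]
\end{lem}

\begin{proof}
Fix $c\in\RR$. We apply Theorem \ref{thm:CR} to each of the odd functions $\partial_iu-cx_i$ and add up the results:
\[
\int\|\nabla^2u-c\,\Id\|_2^2\dd\nu\ge\int a\,|\nabla u-cx|^2\dd\nu .
\]
After expanding the squares this becomes
\begin{equation}\label{eq:expanded}
\int\|\nabla^2u\|_2^2\dd\nu\ge\int a|\nabla u|^2\dd\nu+2c\int\big(\Delta u-\langle\nabla U,\nabla u\rangle\big)\dd\nu-c^2\int\big(n-\langle\nabla U,x\rangle\big)\dd\nu .
\end{equation}
Since $\int Lu\dd\nu=0$, the integral multiplying $2c$ equals $\theta\ell(u)$. For the last integral we start from
\[
\int\chi_j\langle\nabla V,x\rangle\dd\nu=\int\big(n\chi_j+\langle\nabla\chi_j,x\rangle\big)\dd\nu .
\]
As $\langle\nabla V,x\rangle\ge0$ we may let $j\to\infty$, and we get $\int\langle\nabla V,x\rangle\dd\nu=n$. By Euler's identity $\langle\nabla f,x\rangle=pf$, so the last integral in \eqref{eq:expanded} equals $\theta pm$. It remains to choose $c=\ell(u)/(pm)$.
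\end{proof}

The second lemma is pointwise. It is the only place where the assumption $N\le|\cdot|$ is used.

\begin{lem}\label{lem:pointwise}
For every $x\ne0$ and every $\xi\in\RR^n$,
\[
\big\langle(\nabla^2V(x)+a(x)\Id)\,\xi,\xi\big\rangle\ge\big(p+\theta(p-1)\big)\,N(x)^{p-2}\langle\nabla N(x),\xi\rangle^2 .
\]
\end{lem}

\begin{proof}
Since $N$ is convex, $\nabla^2f\succeq(p-1)N^{p-2}\,\nabla N\otimes\nabla N$. This accounts for the term $\theta(p-1)$, and we are left with the matrix $\nabla^2U+a\,\Id$.

Write $\rho=|x|$, $e=x/\rho$ and $\xi=\xi_0e+\xi'$ with $\xi'\perp e$. Our matrix has the eigenvalue $\omega''(\rho)+\omega'(\rho)/\rho$ in the direction $e$, and the eigenvalue $2\omega'(\rho)/\rho$ on $e^\perp$. The assumptions on $w$ say that $w'\ge0$ and $w''+w'/\rho\ge0$. Hence
\begin{equation}\label{eq:matrix}
\big\langle(\nabla^2U+a\,\Id)\xi,\xi\big\rangle\ge\rho^{p-2}\big(p\,\xi_0^2+2|\xi'|^2\big).
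\end{equation}
Let $y=N(x)/\rho\in(0,1]$. We have $\langle\nabla N(x),e\rangle=y$ and $|\nabla N(x)|\le1$, so the component of $\nabla N(x)$ in $e^\perp$ has squared length at most $1-y^2$. By the Cauchy--Schwarz inequality,
\[
\langle\nabla N,\xi\rangle^2\le\Big(\frac{y^2}p+\frac{1-y^2}2\Big)\big(p\,\xi_0^2+2|\xi'|^2\big),
\]
and therefore
\[
pN^{p-2}\langle\nabla N,\xi\rangle^2\le\Big(y^p+\frac p2\,y^{p-2}(1-y^2)\Big)\,\rho^{p-2}\big(p\,\xi_0^2+2|\xi'|^2\big).
\]
The first factor on the right is the value at $1$ of the tangent to the convex function $s\mapsto s^{p/2}$ at the point $y^2$. So it is at most $1$, and \eqref{eq:matrix} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:spectral}]
Let $u\in C_c^\infty(\RR^n)$ be even. The integrated Bochner formula and the two lemmas give
\begin{align*}
\int(Lu)^2\dd\nu&=\int\Big(\|\nabla^2u\|_2^2+\langle\nabla^2V\,\nabla u,\nabla u\rangle\Big)\dd\nu\\
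&\ge\big(p+\theta(p-1)\big)\int N^{p-2}\langle\nabla N,\nabla u\rangle^2\dd\nu+\theta\,\frac{\ell(u)^2}{pm}.
\end{align*}
On the other hand, by the Cauchy--Schwarz inequality,
\[
\ell(u)^2=\Big(\int N^{p-1}\langle\nabla N,\nabla u\rangle\dd\nu\Big)^2\le pm\int N^{p-2}\langle\nabla N,\nabla u\rangle^2\dd\nu .
\]
Now $p+\theta(p-1)+\theta=p(1+\theta)$ and $\ell(u)=-\int(f-m)Lu\dd\nu$, so we have shown that
\begin{equation}\label{eq:dual}
\int(Lu)^2\dd\nu\ge\frac{1+\theta}m\Big(\int(f-m)\,Lu\dd\nu\Big)^2 .
\end{equation}

To conclude we use the standard fact that $L(C_c^\infty)$ is dense among the functions of mean zero in $L^2(\nu)$. We recall the argument from \cite{CFM}, which needs no convexity. If $g\in L^2(\nu)$ is orthogonal to $L(C_c^\infty)$, then $h=ge^{-V}$ solves $\Delta h=-\dv(h\nabla V)$ in the sense of distributions. Hence $g\in H^1_{\mathrm{loc}}$, and $g$ is a weak solution of $Lg=0$. Testing against $\chi_j^2g$ gives $\int|\nabla(\chi_jg)|^2\dd\nu=\int g^2|\nabla\chi_j|^2\dd\nu\to0$, so $g$ is constant.

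We may thus choose $u_j\in C_c^\infty$ with $Lu_j\to f-m$ in $L^2(\nu)$. Since $V$ and $f$ are even, we may replace $u_j$ by its even part. In the limit \eqref{eq:dual} becomes $\var_\nu f\ge\frac{1+\theta}m(\var_\nu f)^2$, which is the claim.
\end{proof}

\section{Small balls in terms of width}\label{sec:width}

We now integrate Proposition \ref{prop:spectral}.

\begin{proof}[Proof of Theorem \ref{thm:shifted}]
Let $f=N^p/p$ and $\Lambda(s)=\log\int e^{-(e^s-1)f}\dd\mu$. Since $f$ has finite moments of all orders, $\Lambda$ is smooth on $[0,\infty)$. With $\theta=e^s-1$ and $\nu$ as in Proposition \ref{prop:spectral},
\[
\Lambda'(s)=-(1+\theta)\int f\dd\nu,\qquad \Lambda''(s)=(1+\theta)^2\var_\nu f-(1+\theta)\int f\dd\nu\le0 .
\]
So $\Lambda$ is concave. As $\Lambda(0)=0$ and $\Lambda'(0)=-k/p$, we get $\Lambda(s)\le-ks/p$, which is the first inequality in \eqref{eq:mu-bounds}. Markov's inequality then gives
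\[
\mu\big(N^p\le t^pk\big)\le e^{\theta t^pk/p}(1+\theta)^{-k/p}.
\]
For $t>0$ the second inequality follows on taking $1+\theta=t^{-p}$. For $t=0$ it is trivial, since $\{N=0\}$ is a proper subspace.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:width}]
Note that $r<\infty$, because $K\ne\RR^n$. Let $N$ be $r$ times the gauge of $K$. Then $K=\{N\le r\}$, and the maximum of $N$ on the unit sphere is exactly $1$. The function $F(\rho)=\gamma(N\le\rho)$ is continuous and strictly increasing on $[0,\infty)$, with $F(0)=0$ and limit $1$ at infinity. Let $M$ be the point where $F(M)=1/2$. By assumption $M\ge r$.

We need two lower bounds on $k=\EE N(G)^2$. By Kwapie\'n's theorem, quoted in the introduction,
\[
k\ge\big(\EE N(G)\big)^2\ge M^2\ge r^2 .
\]
Next, $N$ is the support function of a compact symmetric convex set of circumradius $1$. Hence $N\ge|\langle\cdot,e\rangle|$ for some unit vector $e$, and so $k\ge1$.

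Let $t\in(0,1]$. As in \cite{LO05}, we use the (B) inequality \eqref{eq:B} to move to the median: it implies that $\rho\mapsto F(t\rho)/F(\rho)$ is non-decreasing. Combining this with Theorem \ref{thm:shifted} for $p=2$ and $w=0$, we obtain
\[
\frac{\gamma(tK)}{\gamma(K)}=\frac{F(tr)}{F(r)}\le\frac{F(tM)}{F(M)}\le2F\big(t\sqrt k\big)\le2\,\psi(t)^k .
\]
The first assertion follows, since $k\ge r^2$ and $\psi\le1$. The second one is trivial if $2\sqrt e\,t\ge1$. Otherwise both bounds on $k$ give
\[
2\,\psi(t)^k\le\big(2\sqrt e\,t\big)^k\le\big(2\sqrt e\,t\big)^{r^2}.\qedhere
\]
\end{proof}

We close the section by justifying the claims of optimality. Let $K_n=r_nB_2^n$ be the ball of Gaussian measure $1/2$. Then $r_n^2/n\to1$ by the law of large numbers, and Cram\'er's theorem for the sum $|G|^2$ gives
\begin{equation}\label{eq:cramer}
\lim_{n\to\infty}\frac1n\log\gamma(tK_n)=\log\psi(t),\qquad t\in(0,1).
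\end{equation}
So $\psi(t)$ cannot be replaced by a smaller number in Theorem \ref{thm:width}, even at the price of a larger constant in front. Taking $t$ small, we also see that \eqref{eq:conj} fails for $\kappa>1$, and that for $\kappa=1$ it requires $C\ge\sqrt e$.

Finally, suppose that equality holds in \eqref{eq:chi} for some $\theta>0$. Then the concave function $\Lambda$ is affine on an interval $[0,s_0]$. In particular $\Lambda''(0)=0$, that is, $\var_\gamma f=\int f\dd\gamma$ for $f=N^2/2$. The Hermite expansion shows that an even function $g$ in the Gaussian Sobolev space satisfies
\begin{equation}\label{eq:even-poincare}
\var_\gamma g\le\frac12\int|\nabla g|^2\dd\gamma,
\end{equation}
with equality only for polynomials of degree at most $2$. Since $\frac12|\nabla f|^2\le f$, we must have equality in \eqref{eq:even-poincare} for $g=f$. Thus $N(x)^2=\langle Px,x\rangle$ for a symmetric matrix with $0\preceq P\preceq\Id$. The identity $\var_\gamma f=\int f\dd\gamma$ now says that $\tr P^2=\tr P$, so $P$ is an orthogonal projection and $N(x)=|Px|$.

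\section{A transport inequality for even measures}\label{sec:transport}

In the previous argument the bound $N\le|\cdot|$ was used for each of the tilted measures. The variance of $N$, in contrast, is only known for $\gamma$ itself. For Theorem \ref{thm:variance} we therefore need to compare the tilted measure with $\gamma$ in a single step.

Let $v:\RR^n\to\RR$ be even, convex and non-constant, with gradient of at most polynomial growth. Let $\nu$ be the probability measure proportional to $e^{-v}\gamma$. We rely on three known results.
\begin{itemize}
\item There is a unique (up to null sets) gradient of a convex function, denoted by $T$, that pushes $\gamma$ forward to $\nu$ (\cite{Bre}, \cite{McC}).
\item Since both densities are positive and locally H\"older continuous on $\RR^n$, the map $T$ is a $C^1$ diffeomorphism of $\RR^n$. This is Caffarelli's regularity theorem (\cite{Caf92}); see \cite{CF} for the case of unbounded domains.
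\item Since $v$ is convex, $T$ is $1$-Lipschitz. This is Caffarelli's contraction theorem (\cite{Caf00}).
\end{itemize}

\begin{prop}\label{prop:transport}
Let $X=T(G)$, and put
\[
D=\EE\langle\nabla v(X),X\rangle,\qquad J=\EE\langle\nabla v(X),G-X\rangle .
\]
Then $D>0$ and $J>0$, and every locally Lipschitz function $g$ with gradient of at most polynomial growth satisfies
\[
\big(\EE\langle\nabla g(G),G-X\rangle\big)^2\le2\var\big(g(G)\big)\cdot\frac{DJ}{2D+J}.
\]
\end{prop}

Integration by parts against the transport map is a classical technique (\cite{Cor}). A Poincar\'e inequality was applied to the displacement in \cite{FIL}, in order to estimate the deficit in the logarithmic Sobolev inequality, and parity was combined with optimal transport in \cite{AR}. What matters here is that we estimate the Hessian of the potential as well as the transport cost, with no loss when $v$ is a multiple of $|x|^2$.

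\begin{proof}
Let $\xi(x)=x-T(x)$, which is a gradient field, and let $H(x)$ be its Jacobian matrix. By the results above $H(x)$ is symmetric, with eigenvalues $\lambda_1(x),\dots,\lambda_n(x)$ in $[0,1)$. Below $\xi$, $H$ and $\lambda_i$ are evaluated at $G$. We introduce the quantities
\[
A=\EE\tr H,\qquad B=\EE\|H\|_2^2,\qquad Q=\EE|\xi|^2,\qquad S=\frac{B+Q}2 .
\]
Note that $Q>0$, because $\nu\ne\gamma$.

Both measures are even, so $T$ is odd by uniqueness. The coordinates of $\xi$ thus have mean zero, and the Gaussian Poincar\'e inequality gives $Q\le B$. Symmetry enters the proof only here. We record that
\begin{equation}\label{eq:order}
0<Q\le S\le B .
\end{equation}

Next we compute $D$ and $J$. If $Z$ is a $C^1$ vector field in $L^2(\nu)$ with $\dv Z\ge0$, then
\[
\int\dv Z\dd\nu=\int\langle Z(x),x+\nabla v(x)\rangle\dd\nu(x).
\]
Indeed, this holds for $\chi_jZ$ by integration by parts, and we may let $j\to\infty$ by monotone and dominated convergence. The choices $Z(x)=x$ and $Z=T^{-1}$ yield
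\begin{equation}\label{eq:ibp}
\EE\langle X+\nabla v(X),X\rangle=n,\qquad \EE\langle X+\nabla v(X),G\rangle=\EE\tr(\Id-H)^{-1}.
\end{equation}
Gaussian integration by parts gives $\EE\langle G,\xi\rangle=A$. As $X=G-\xi$, it follows that $\EE|X|^2=n-2A+Q$ and $\EE\langle X,\xi\rangle=A-Q$. The first identity in \eqref{eq:ibp} now shows that
\begin{equation}\label{eq:D}
D=2A-Q,
\end{equation}
and the difference of the two identities shows that
\begin{equation}\label{eq:J}
J=\EE\sum_i\frac{\lambda_i}{1-\lambda_i}-A+Q=Q+B+\EE\sum_i\frac{\lambda_i^3}{1-\lambda_i}.
\end{equation}

By the Cauchy--Schwarz inequality,
\[
B^2=\Big(\EE\sum_i\lambda_i^2\Big)^2\le\Big(\EE\sum_i\frac{\lambda_i^3}{1-\lambda_i}\Big)\Big(\EE\sum_i\lambda_i(1-\lambda_i)\Big).
\]
The last factor equals $A-B$, and it is positive since $B>0$ and $\lambda_i<1$. Moreover, \eqref{eq:D} and \eqref{eq:order} give
\[
0<2(A-B)=D+Q-2B\le D-S .
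\]
Inserting these estimates in \eqref{eq:J}, and using $B\ge S$ once more, we find
\[
J\ge2S+\frac{B^2}{A-B}\ge2S+\frac{2S^2}{D-S}=\frac{2SD}{D-S}.
\]
In particular $D$ and $J$ are positive, and the last inequality rearranges to
\begin{equation}\label{eq:S}
S\le\frac{DJ}{2D+J}.
\end{equation}

It remains to bring in $g$. Let $\delta=\langle G,\xi\rangle-\tr H$. Then $\EE\delta=0$ and $\EE\langle\nabla g(G),\xi\rangle=\EE\,[g(G)\delta]$. Since $\xi$ is a gradient, the integrated Bochner formula for $\gamma$ states that
\[
\EE\delta^2=\EE\|H\|_2^2+\EE|\xi|^2=2S .
\]
The formula applies because $\xi$ is $C^1$ and Lipschitz: it holds for the mollifications of $\xi$, and one passes to the limit by dominated convergence. Hence $\big(\EE\langle\nabla g(G),\xi\rangle\big)^2\le2S\var g(G)$, and we conclude by \eqref{eq:S}.
\end{proof}

\section{Small balls in terms of variance}\label{sec:variance}

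We apply Proposition \ref{prop:transport} with $v$ and $g$ both proportional to $N^p$. Homogeneity then allows us to estimate every term by a single moment of $N(X)$.

\begin{proof}[Proof of Theorem \ref{thm:variance}]
We may assume that $\EE N(G)^p=1$. Write $k=k_p$ and $f=N^p/p$, so that $2\var f(G)=1/k$. Fix $\theta>0$, let $X$, $D$ and $J$ be as in Proposition \ref{prop:transport} for $v=\theta f$, and put
\[
b=b(\theta)=\big(\EE N(X)^p\big)^{1/p}>0 .
\]
At almost every $x$ the seminorm $N$ is differentiable, with $\langle\nabla N(x),x\rangle=N(x)$ and $\langle\nabla N(x),y\rangle\le N(y)$ for all $y$. Hence $D=\theta b^p$, and by H\"older's inequality
\[
J\le\theta\,\EE\big[N(X)^{p-1}N(G)\big]-\theta b^p\le\theta(b^{p-1}-b^p)=D\,\frac{1-b}b .
\]
Since $J>0$ this forces $b<1$. In the same way,
\[
\EE\langle\nabla f(G),G-X\rangle\ge1-\EE\big[N(G)^{p-1}N(X)\big]\ge1-b .
\]
The expression $DJ/(2D+J)$ increases with $J$, so Proposition \ref{prop:transport} for $g=f$ gives
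\[
(1-b)^2\le\frac Dk\cdot\frac{1-b}{1+b}.
\]
In other words,
\begin{equation}\label{eq:key}
\theta\,b(\theta)^p\ge k\big(1-b(\theta)^2\big)\qquad\text{for every }\theta>0 .
\end{equation}

This is a differential inequality for the Laplace transform $Z(\theta)=\EE e^{-\theta f(G)}$, because $-(\log Z)'(\theta)=b(\theta)^p/p$. To integrate it, consider the decreasing bijection $\Theta:(0,1]\to[0,\infty)$ defined by $\Theta(s)=k(1-s^2)s^{-p}$. Inequality \eqref{eq:key} says that $\theta\ge\Theta(b(\theta))$, and hence $b(\Theta(s))\ge s$ for $s\in(0,1)$. Therefore, for $t\in(0,1]$,
\begin{align}
-\log Z(\Theta(t))&\ge-\int_t^1\frac{s^p}p\,\Theta'(s)\dd s=\frac{t^p\,\Theta(t)}p+k\int_t^1\frac{1-s^2}s\dd s\notag\\
&=\frac{t^p\,\Theta(t)}p-k\log\psi(t).\label{eq:integrated}
\end{align}
By Markov's inequality,
\[
\PP\big(N(G)\le t\big)\le e^{t^p\Theta(t)/p}\,Z(\Theta(t))\le\psi(t)^k,
\]
which proves \eqref{eq:var-tail}, the case $t=0$ being trivial. When $p=2$, the relation $\theta=\Theta(t)$ means that $t^{-2}=1+\theta/k$, and \eqref{eq:integrated} simplifies to $Z(\theta)\le t^k=(1+\theta/k)^{-k/2}$. This is \eqref{eq:gamma}, with $\theta=2\lambda$.
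\end{proof}

A few comments are in order. For the Euclidean norm and fixed $p$ one has $k_p/n\to1$ and $(\EE|G|^p)^{1/p}/\sqrt n\to1$ as $n\to\infty$. So \eqref{eq:cramer} shows that the function $\psi$ is optimal in \eqref{eq:var-tail} as well, for every $p$.

If $N\le|\cdot|$, then \eqref{eq:even-poincare} applied to $N^2$ gives $k_2\ge\EE N(G)^2$. Thus Theorem \ref{thm:variance} contains the Gaussian case of \eqref{eq:mu-bounds}, and provides a second proof of Theorem \ref{thm:width}. It can be much stronger. For the norm of $\ell_4^n$ the quantity $\EE N(G)^2$ is of order $\sqrt n$, while $k_1$ is of order $n$ (see \cite{PV}). On the other hand, the transport argument does not give the concavity in Theorem \ref{thm:shifted}.

Symmetry cannot be dropped. The function $N(x)=\big(\sum_i\max(x_i,0)^2\big)^{1/2}$ is convex, positively homogeneous and bounded by $|x|$, but it vanishes with probability $2^{-n}$. It therefore violates \eqref{eq:var-tail} for small $t$ and \eqref{eq:chi} for large $\theta$.

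\section{The sphere and other rotationally invariant distributions}\label{sec:sphere}

Lata{\l}a and Oleszkiewicz transferred \eqref{eq:LO} to the uniform probability measure $\sigma$ on $\Sph^{n-1}$, with some further loss in the constants (\cite[Theorem 3]{LO05}). For Laplace transforms the transfer is exact. Indeed, in polar coordinates \eqref{eq:chi} becomes
\begin{equation}\label{eq:sphere}
\int_{\Sph^{n-1}}\big(1+\theta N^2\big)^{-n/2}\dd\sigma\le(1+\theta)^{-n\alpha/2},\qquad\text{where }\alpha=\int_{\Sph^{n-1}}N^2\dd\sigma .
\end{equation}
This determines the optimal exponential rate for the lower tail of a norm on the sphere.

\begin{cor}\label{cor:sphere}
Let $N\le|\cdot|$ be a seminorm on $\RR^n$ with $\alpha=\int N^2\dd\sigma<1$. Then for every $\beta\in(0,\alpha)$,
\[
\sigma\big(N^2\le\beta\big)\le\left[\Big(\frac\beta\alpha\Big)^{\alpha}\Big(\frac{1-\beta}{1-\alpha}\Big)^{1-\alpha}\right]^{n/2}.
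\]
\end{cor}

\begin{proof}
By \eqref{eq:sphere} and Markov's inequality, $\sigma(N^2\le\beta)\le(1+\theta\beta)^{n/2}(1+\theta)^{-n\alpha/2}$. We take $\theta=\frac{\alpha-\beta}{\beta(1-\alpha)}$, for which $1+\theta\beta=\frac{1-\beta}{1-\alpha}$ and $1+\theta=\frac\alpha\beta\cdot\frac{1-\beta}{1-\alpha}$.
\end{proof}

When $N(x)=|Px|$ for an orthogonal projection $P$ of rank $k=\alpha n$, this is the bound used by Dasgupta and Gupta (\cite{DG}) in their proof of the Johnson--Lindenstrauss lemma. In that case $N^2$ has the beta distribution with parameters $k/2$ and $(n-k)/2$, and Stirling's formula shows that the exponential rate is attained as $n\to\infty$ with $\alpha$ and $\beta$ fixed.

Moments do not depend on the radial part of the distribution, except through a common factor. So projections are extremal for every rotationally invariant law, in the following sense.

\begin{cor}\label{cor:moments}
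Let $Y$ be a rotationally invariant random vector in $\RR^n$ with $\PP(Y=0)=0$, and let $P$ be an orthogonal projection of rank $k\ge1$. Let $N\le|\cdot|$ be a seminorm with $\int N^2\dd\sigma\ge k/n$. Then
\[
\EE N(Y)^q\le\EE|PY|^q\quad\text{for }-k<q<0,\qquad \EE N(Y)^q\ge\EE|PY|^q\quad\text{for }0<q<2 .
\]
\end{cor}

\begin{proof}
We have $\EE N(G)^2\ge k$, so \eqref{eq:chi} gives $\EE e^{-\theta N(G)^2/2}\le\EE e^{-\theta|PG|^2/2}$ for all $\theta\ge0$. For $z>0$ there are the representations
\[
z^q=c_q\int_0^\infty e^{-\theta z^2/2}\,\frac{\mathrm{d}\theta}{\theta^{1+q/2}}\quad(q<0),\qquad
z^q=c_q\int_0^\infty\big(1-e^{-\theta z^2/2}\big)\frac{\mathrm{d}\theta}{\theta^{1+q/2}}\quad(0<q<2),
\]
with constants $c_q>0$. By Tonelli's theorem they prove the corollary for $Y=G$. In general
\[
\EE N(Y)^q=\EE|Y|^q\int N^q\dd\sigma,
\]
and likewise for $|PY|$. Since $q>-n$, the number $\EE|G|^q$ is positive and finite. The Gaussian case therefore gives the inequalities for $\sigma$, and these give the inequalities for $Y$.
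\end{proof}

The range of negative moments is the largest meaningful one, since $\EE|PY|^{-k}=\infty$ whenever $k<n$.

\end{document}
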